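# The mod 3 cohomology of the classifying space of $E_8$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We identify $H^*(BE_8;\mathbb F_3)$, up to filtration, with the cohomology of an explicit action of $\mathbb G_a^2$ on $\mathbb A^{10}$. We compute its Poincaré series and the Hilbert series of the mod 3 invariants of $W(E_8)$. We prove the Kameko–Mimura conjecture on Weyl group invariants, and we show that Adams' detection conjecture fails for $E_8$, first in degree 113.

## 1. Introduction

Let $G$ be a compact, simply connected, simple Lie group with maximal torus $T$ and Weyl group $W$, and let $p$ be odd. By Borel, $H^*(BG;\mathbb F_p)=H^*(BT;\mathbb F_p)^W$ unless $(G,p)$ is one of
$$(F_4,3),\quad (E_6,3),\quad (E_7,3),\quad (E_8,5),\quad (E_8,3).$$

**Previous results.** In the first four cases the following is known.

- The cohomology is determined additively, by work of Toda, Kono, Mimura, Sambe and Kameko (see [KM2]). Mimura, Sambe and Tezuka computed the invariants for $E_6$ [MST].
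- Restriction to the Weyl invariants is onto. Kameko and Mimura proved this and conjectured it for $(E_8,3)$ [KM2].
- The cohomology is detected on elementary abelian $p$-subgroups [Br, KY]. Adams conjectured this for all compact connected Lie groups and odd $p$. Fan found the counterexamples $PU(p^2)$ [F], which are not simply connected.

For $(E_8,3)$, the Rothenberg–Steenrod spectral sequence does not collapse [KM1], and the Chern class $c_{162}$ of the adjoint representation is nonzero [K]. To my knowledge, the additive structure, surjectivity and detection were all open. We settle all three.

**The model.** From now on $G=E_8$, $k=\mathbb F_3$ and $H=H^*(BG;k)$. Let $Y\cong\mathbb A^{10}_{\mathbb Z_{(3)}}$ be the space of polynomials
$$x^3+(a_4t+a_{10})x^2+(at^3+a_8t^2+a_{14}t+a_{20})x+t^5+a_{12}t^3+a_{18}t^2+a_{24}t+a_{30}.$$
The group $V=\mathbb G_a^2$, with coordinates $(s,r)$, acts on $Y$ by the substitution
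$$t\mapsto t-as/5,\qquad x\mapsto x+st-as^2/10+r.$$
Give $a,a_i,s,r$ the weights $2,i,4,10$. Put $R=k[Y]$ and $E=H^*(V,R)$. Write $E^{n,w}$ for the part of $E^n$ of weight $w$, and give it total degree $n+2w$.

**Theorem A.** *The ring $H$ has a multiplicative filtration with $\operatorname{gr}H\cong E$ and $E^0=H^*(BT;k)^W$. The analogous statement holds over $\mathbb Z_{(3)}$. In particular, $H^*(BE_8)\to H^*(BT)^W$ is onto with either coefficient ring, and the Kameko–Mimura conjecture is true.*

Write $[d]=1-q^d$ and define
$$M=\frac1{[2][8][12][14][18][20][24][30]},$$
$$A_\pm=\frac{(1\pm q^{-11})(1\pm q^{-5})(1\pm q^{13})(1\pm q^{67})\,[62]}{[2][-18][54][60][216]},$$
$$B_\pm=\frac{(1\pm q^{-2})(1\pm q^{4})\big([124]\pm(q^{22}+q^{76})[26]\big)}{[2][18][24][72][162]}.$$
With $\varepsilon=q^{10}+q^{28}+q^{82}$, put
$$\eta_0=q^{126}+\varepsilon(q^{46}+q^{100}+q^{118}+q^{124}),\quad \eta_1=q^{130}+\varepsilon(q^{126}+q^{128}),\quad \eta_2=\varepsilon q^{130},$$
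and $\eta_n=0$ for $n\ge3$. For $n\geq1$ set
$$\tau_n=\frac{\eta_{n-1}+\eta_n}{[2][162][216]},\qquad \sigma_n=\tau_n+\frac12\sum_\pm\Big((\pm q^6)^nB_\pm+(\pm q^{15})^nA_\pm\Big).$$

**Theorem B.** *The Hilbert series of $H^*(BT;k)^W$, graded by polynomial degree, is $M+\sigma_1$. For $n\ge1$, that of $E^n$ is $\sigma_n+\sigma_{n+1}$. Hence, with $q=u^2$,*
$$\sum_i\dim H^i(BE_8;\mathbb F_3)\,u^i=M+(1+u)\left[\tau_1+u\tau_2+u^2\tau_3+\frac12\sum_\pm\left(\frac{\pm u^{12}B_\pm}{1\mp u^{13}}+\frac{\pm u^{30}A_\pm}{1\mp u^{31}}\right)\right].$$

For example, the series of the invariants begins
$$\frac{1+q^4+q^8+q^{10}+q^{12}+q^{14}+q^{16}+q^{18}+2q^{20}+q^{22}+3q^{24}+2q^{26}+5q^{28}+\cdots}{1-q^2}.$$

**Theorem C.** *Let $K\subset H$ be the ideal of classes that vanish on every elementary abelian 3-subgroup. Then $K$ is free of rank 33 over a polynomial subring with generators of degrees $4,324,432$. Its Poincaré series is*
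$$u\tau_1+u^2\tau_2+u^3\tau_3=u^{113}+\cdots.$$
*Thus $(E_8,3)$ is the only counterexample to Adams' conjecture among simply connected simple groups.*

We do not give a presentation of the unfiltered ring $H$.

**Method.** In [MST], one reflection sends $h_{12},h_{16},h_{18}$ to $h_{12}+d_8x_4$, $h_{16}-d_8x_8$, $h_{18}+d_8y_{10}$. Regarding $d_8$ as a free parameter gives an action of an additive group. Section 2 constructs the analogue for $E_8$, using Shioda's work on rational elliptic surfaces [Sh]. Shepherd-Barron [SB] earlier related deformations of simple singularities to the integral cohomology of flag varieties.

We then study $E$ as a sheaf on a projective line. On one chart, an algebraic upper bound (§4) matches a topological lower bound (§5). Steenrod operations give control of the second chart (§6). The undetected classes come from the first cohomology of a plane cubic (§7).

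## 2. The spectral sequence

Let $S=H^*(BT;\mathbb Z_{(3)})$ and $\Gamma=H^*_T(G/T;\mathbb Z_{(3)})$, graded by weight, which is half the degree. The ring $\Gamma$ is free of rank $|W|$ over $S$, and
$$\Gamma_{\mathbb Q}=S_{\mathbb Q}\otimes_{S_{\mathbb Q}^W}S_{\mathbb Q}\subset\prod_WS_{\mathbb Q}.$$

The simplicial space $EG\times_G(G/T)^{\bullet+1}$ has realization $BG$. By Leray–Hirsch, its cohomology is the cobar complex of the Hopf algebroid $(S,\Gamma)$. The skeleton filtration $F^n$ therefore gives a multiplicative spectral sequence from the cohomology of $(S,\Gamma)$ to $H^*(BG;\mathbb Z_{(3)})$, and likewise mod 3. Its edge map is restriction to $BT$.

**Lemma 2.1.** *Let $O\subset\Gamma_{\mathbb Q}$ be a subring that contains both copies of $S$ and is finite and free over the first. Then $O=\Gamma_{\mathbb Q}\cap\prod_WS$, and $O/3\to\prod_WS/3$ is injective.*

*Proof.* Integrality gives $O\subset\prod_WS$. Since $W$ acts faithfully on $S/3$, independence of automorphisms shows that $O/3\to\prod_WS/3$ is onto over the fraction field of $S/3$. Both modules are free of rank $|W|$, so the map is injective. Hence $O$ is saturated in $\prod_WS$. ∎

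Over $\mathbb Q$, a unique element of $V$ removes $a_4$ and $a_{10}$. Thus $Y_{\mathbb Q}=V\times Y_0$, where $Y_0=\{a_4=a_{10}=0\}$. We use the following theorem of Shioda [Sh]. For the generic $f\in Y_0$, the geometric Mordell–Weil group of $y^2=f(x,t)$ over the $t$-line is the $E_8$ lattice. Its splitting field is the fraction field of the polynomial ring on the reflection representation of $W(E_8)$, and $\mathbb Q[Y_0]$ is the graded ring of invariants.

**Lemma 2.2.** *There is a graded morphism $\phi:\operatorname{Spec}S\to Y$ such that $\phi^*\mathbb Q[Y]^V=S_{\mathbb Q}^W$ and the action map $\psi:V\times\operatorname{Spec}S\to Y$ is finite and faithfully flat.*

*Proof.* Use coordinates $m_1,\dots,m_8$ for a subsystem $D_8$, so that $S=\mathbb Z_{(3)}[m]$. Let $g=\sum_{i=0}^4g_iz^i$, where
$$g_4=t,\quad g_3=h_2t+h_8,\quad g_2=h_4t+h_{10},\quad g_1=t^2+h_6t+h_{12},\quad g_0=m_1\cdots m_8\,t+h_{14}.$$
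There are unique $h_i\in S^{W(D_8)}$ for which the discriminant of $g$ with respect to $t$ is $\prod(z-m_i^2)$. By the classical formula [We], the Jacobian of $v^2=g$ is $y^2=f$, where
$$f=x^3+g_2x^2+(g_1g_3-4g_0g_4)x+g_1^2g_4+g_0g_3^2-4g_0g_2g_4.$$
Translating $t$ to remove the $t^4$ term defines $\phi$.

*Finiteness.* Suppose that, over $\bar k$, the point $\phi(m)$ lies in the orbit of $x^3+t^5$. Then, for some constant $\gamma$,
$$g_2=0,\qquad g_1g_3=tg_0,\qquad (tg_1^2+g_0g_3^2)'=2(t+\gamma)^4.$$
Comparing degrees shows that $g_3$ is constant. If $g_3\ne0$, then $g_1=t(t+\lambda)$ and $g_0=g_3(t+\lambda)$. The last equation becomes $2t^3(t+\lambda)+g_3^3=2(t+\gamma)^4$, which forces $\gamma=g_3=0$, a contradiction.

So $g_3=g_0=0$ and $g_1(g_1+2tg_1')=2(t+\gamma)^4$. This gives $g_1=(t+\gamma)^2$ and then $\gamma=0$. Hence $m=0$. The stabilizer of $x^3+t^5$ is defined by $s^3=r^3=0$. By graded Nakayama, $\psi$ is finite. Its source and target are regular of the same dimension, so it is faithfully flat.

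*Invariants.* It follows that $\mathbb Q[m]$ is finite over $\mathbb Q[Y_0]$. The degree is the product of the weights of $Y_0$, which is $|W|$.

At $z=m_i^2$, the polynomial $g$ is a square in $\mathbb Q(m)[t]$. The difference of the two resulting points of $v^2=g$ is a nonzero point $P_i$ of the Jacobian. The group $W(D_8)$ permutes the $\pm P_i$ as it permutes the $\pm m_i$. That representation is irreducible and the Mordell–Weil group is torsion-free, so the $P_i$ are independent.

Thus $\mathbb Q(m)$ contains the splitting field, and equals it by degrees. Taking integral closures, $\mathbb Q[Y_0]$ is the invariant ring of a reflection group of type $E_8$ containing $W(D_8)$. There are two such groups, corresponding to the two even unimodular overlattices of $D_8$. They are exchanged by $m_8\mapsto-m_8$, and we choose the coordinates on $T$ accordingly. ∎

**Proposition 2.3.** *The mod 3 spectral sequence has $E_2=E$, and $E^0=(S/3)^W$. The analogous statements hold over $\mathbb Z_{(3)}$. Every nonzero differential raises $n$ by at least 5.*

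*Proof.* The groupoid $\{(m,v,m'):v\phi(m)=\phi(m')\}$ is a base change of $\psi$. Its coordinate ring is therefore finite and free over $S$, and rationally it is $\Gamma_{\mathbb Q}$. By Lemma 2.1 it equals $\Gamma$. The structure maps agree because they agree rationally. By faithfully flat descent, $(S,\Gamma)$ computes the cohomology of $[Y/V]$.

The description of $E^0$ follows from the injectivity in Lemma 2.1. All weights in $E$ are even, so the length of a differential is $1$ mod 4. ∎

## 3. Finiteness and local cohomology

We work over $k$, where the substitution is $t\mapsto t+as$, $x\mapsto x+st-as^2+r$. Write $V=\mathbb G_s\times\mathbb G_r$. Let $\alpha=[s]$, $\alpha'=[s^3]$ and $\gamma=[r]$ in $E^1$. Let $\beta\in E^{2,12}$ and $\delta\in E^{2,30}$ be the classes of the Witt cocycles $s_1^2s_2+s_1s_2^2$ and $r_1^2r_2+r_1r_2^2$. Put
$$\nu=w-6n,$$
so that $\nu(\beta)=0$.

Let $I\subset R$ be generated by all the variables except $a_{12}$ and $a_{30}$. Then $R/I=k[V/V_1]$, where $V_1$ is the Frobenius kernel. By Shapiro's lemma,
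$$H^*(V,R/I)=\Lambda(\alpha,\gamma)\otimes k[\beta,\delta].$$
Each $I^j/I^{j+1}$ is induced from a finite-dimensional $V_1$-module. So $R$ has a filtration, finite in each weight, whose quotients are nonnegative shifts of $R/I$. Consequently
$$E^{n,w}=0\ \text{ for }\nu<-2,\qquad E^{2,12}=k\beta.\tag{3.1}$$

**Lemma 3.1.** *Let $\beta',\delta'\in E^2$ be homogeneous classes mapping to $\pm\beta,\pm\delta$ in $H^*(V,R/I)$. Then $E$ is a finite module over $E^0[\beta',\delta']$.*

*Proof.* Choose a homogeneous system of parameters $\pi_1,\dots,\pi_8$ of $E^0$. By Lemma 2.2, its zero set in $Y$ is that of $I$. So it is a regular sequence on $R$, and $R/(\pi)$ has a finite filtration by shifts of $R/I$. Thus $H^*(V,R/(\pi))$ is finite over $k[\beta',\delta']$. Now apply the long exact sequence and graded Nakayama to each $\pi_i$ in turn. ∎

In particular, all these ideals $\mathfrak b=(\beta',\delta')$ have the same radical. The next lemma adapts the local cohomology argument of Greenlees [Gr].

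**Lemma 3.2.** *We have $H^1_{\mathfrak b}(E)^n=0$ for $n\ge0$. For $n\ge1$, there is an isomorphism of graded $E^0$-modules $H^0_{\mathfrak b}(E)^n\cong H^2_{\mathfrak b}(E)^{n-1}$.*

*Proof.* Let $C(N)$ be the total complex of the double cobar complex $N\otimes k[s]^{\otimes\bullet}\otimes k[r]^{\otimes\bullet}$. The Witt cocycles act by commuting chain maps. Form the Koszul complex on $\beta^j,\delta^j$,
$$C(N)\to C(N)[2j]^{\oplus2}\to C(N)[4j].$$
For $N=R/I$, its total cohomology is $H^*(V,R/I)/(\beta^j,\delta^j)$ shifted down by $4j-2$, and so lies in degrees $\le0$. The filtration gives the same bound for $N=R$.

Passing to the colimit over $j$ gives a three-column spectral sequence starting from $H^i_{\mathfrak b}(E)^n$, whose abutment vanishes for $i+n>0$. Both claims follow. ∎

## 4. An upper bound

**Proposition 4.1.** *The Hilbert series of $E/(\beta-1)$, graded by $\nu$, is coefficientwise at most $(1+q^6)B_+$.*

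Write $\widehat H(N)=H^*(\mathbb G_s,N)[\beta^{-1}]$. We compute $\widehat H(R)$ and then bound its $\mathbb G_r$-cohomology.

**Step 1: coordinates.** Put
$$\varphi(\zeta)=\zeta^3+w_4\zeta^2+w_8\zeta+w_{12}=\prod_{i=1}^3(\zeta-\zeta_i),\qquad Q(\zeta)=q_0\zeta^2+q_1\zeta+q_2,$$
and $\ell_i=x-\zeta_it-a\zeta_i^2$. Parametrize $Y$ by
$$(t^2+ax)\big(t^3+a^2(w_8t-w_4x+aw_{12})\big)+\ell_1\ell_2\ell_3+\sum_i\frac{Q(\zeta_i)}{\varphi'(\zeta_i)}\prod_{j\ne i}\ell_j+p_0x+p_1t+p_2.$$
The sum is polynomial in the parameters, because $\sum_i\zeta_i^m/\varphi'(\zeta_i)$ is polynomial for all $m\geq0$. Modulo $a$, Lagrange interpolation shows that the parameters are the original coefficients. By graded Nakayama they are coordinates on $Y$.

The substitution by $s$ fixes $t^2+ax$ and has the effect of $\zeta_i\mapsto\zeta_i-s$ on the other factors. So $\mathbb G_s$ acts by
$$\varphi(\zeta)\mapsto\varphi(\zeta+s),\quad Q(\zeta)\mapsto Q(\zeta+s),\quad p_1\mapsto p_1+p_0s,\quad p_2\mapsto p_2+ae,$$
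where $e=p_1s-p_0s^2$. The norms
$$N_{54}=\prod_iQ(\zeta_i),\qquad N_{72}=\prod_i(p_1+p_0\zeta_i),\qquad N_{90}=\prod_i\big(p_2+a(p_1\zeta_i-p_0\zeta_i^2)\big)$$
are invariant. They are monic cubics in $q_2,p_1,p_2$ respectively.

**Step 2: the cohomology of $\mathbb G_s$.** The action on $R_0=k[w_4,w_8,w_{12}]$ is the mod 3 Weierstrass Hopf algebroid. Its integral cohomology with $\beta$ inverted is $k[\beta^{\pm1},\Delta]\otimes\Lambda(\alpha)$, where $\Delta=\operatorname{disc}\varphi$ has weight 24 [Ba, §5]. The Bockstein of $\alpha'$ is $\pm\beta$, so
$$\widehat H(R_0)=k[\beta^{\pm1},\Delta]\otimes\Lambda(\alpha,\alpha').$$

Call a finite-dimensional graded $\mathbb G_s$-module $D$ *negligible* if it is free over the Frobenius kernel. Then $\widehat H(N\otimes D)=0$ for every bounded-below graded equivariant $R_0$-module $N$. To see this, filter $N$ by powers of $(w_4,w_8)$ and apply Shapiro's lemma.

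Let $D_j$ be the part of $k[q_0,q_1]\{1,q_2,q_2^2\}$ of polynomial degree $j$. Then $D_1$, and $D_j/q_0D_{j-1}$ for $j\ge2$, are Jordan blocks of size 3. So $D_j$ is negligible for $j\ge1$.

Similarly, $k[p_0]\{1,p_1,p_1^2\}$ is negligible in degrees $\ge2$. The cocycle $e$ defines a negligible extension of $k$ by $\langle p_0,p_1\rangle$. With $\epsilon=[e]$, this gives
$$\widehat H(R_0[p_0,p_1])=\widehat H(R_0)[N_{72}]\{1,\epsilon\},$$
$$\widehat H(R)=k[N_{54},N_{90}]\otimes\widehat H\big(R_0[a,p_0,p_1]\{1,p_2,p_2^2\}\big).$$

Filter the last module by degree in $p_2$. Then $d_1p_2=a\epsilon$ and $d_1p_2^2=2ap_2\epsilon$. The class $p_2\epsilon$ lifts to $\epsilon'=[p_2e-ae^2]$, and the coboundary of $p_2^2$ shows that $a\epsilon'=0$.

The cochain $p_2^2e+ap_2e^2$ has coboundary $a^2$ times the Witt cocycle evaluated on $e$. The latter has weight 84 and is cubic in $p_0,p_1$, so its class is a scalar multiple of $\beta N_{72}$. Setting $p_0=0$ shows that the scalar is nonzero. Hence
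$$d_2(p_2^2\epsilon)=\pm a^2\beta N_{72}.$$

It follows that $\widehat H(R)$ is free over $k[\beta^{\pm1}]\otimes\Lambda(\alpha,\alpha')$. Its quotient by $(\beta-1,\alpha,\alpha')$ has even and odd parts
$$L_0=k[a,\Delta,N_{54},N_{72},N_{90}]/(a^2N_{72}),\qquad L_1=(L_0/a)\{\epsilon,\epsilon'\}.$$

**Step 3: the action of $\mathbb G_r$.** Restrict to the $V$-stable locus $a=a_4=a_{10}=a_{14}=a_{20}=0$. Filtering by powers of $a_8$ shows that its $\widehat H$ is $k[\beta^{\pm1},a_8,a_{18},a_{24},a_{30}]\otimes\Lambda(\alpha)$. The classes $\Delta,N_{54},N_{72},N_{90}$ restrict to $-a_8^3,a_{18}^3,a_{24}^3,a_{30}^3$. So on $L_0/a$ the group $\mathbb G_r$ fixes $\Delta$ and $N_{72}$, and acts by
$$N_{54}\mapsto N_{54}-\Delta r^3,\qquad N_{90}\mapsto N_{90}+r^9.$$

The lowest $\nu$-degrees in $L_1$ are $22,46,52$, so $\epsilon$ is fixed and $\epsilon'\mapsto\epsilon'+\lambda r^3\epsilon$. Restrict to the stable locus on which only $a_{12},a_{20},a_{24},a_{30}$ are nonzero. There $\epsilon\notin(\alpha,\alpha')$, $\epsilon'=a_{30}\epsilon$, and $a_{30}\mapsto a_{30}+a_{20}r+r^3$. Hence $\lambda=1$.

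Put $L=k[\Delta,N_{54},N_{90}]$. Filtering by powers of $(\alpha,\alpha')$ and of $a$, the module $\widehat H(R)/(\beta-1)$ has associated graded
$$\Lambda(\alpha,\alpha')\otimes\left(\frac{k[a,N_{72}]}{(a^2N_{72})}\otimes L\ \oplus\ k[N_{72}]\otimes L\otimes\langle\epsilon,\epsilon'\rangle\right).\tag{4.1}$$

**Step 4: the cohomology of $\mathbb G_r$.** Shapiro's lemma removes $N_{90}$ and replaces $\mathbb G_r$ by its second Frobenius kernel. This has group algebra $k[\partial_0,\partial_1]/(\partial_0^3,\partial_1^3)$.

The operator $\partial_0$ acts as zero and contributes $\Lambda(\gamma)\otimes k[\delta]$. The invariant $N_{54}^3$ contributes a polynomial generator. It remains to treat $\partial_1$, which lowers weight by 30, on $k[\Delta]\{1,N_{54},N_{54}^2\}$.

Let $J_i(d)$ denote a Jordan block of size $i$ with socle in degree $d$. This module and its tensor product with $J_2(0)$ are, respectively,
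$$J_1(0)\oplus J_2(24)\oplus\bigoplus_{j\ge2}J_3(24j),$$
$$J_2(0)\oplus J_1(54)\oplus J_3(24)\oplus\bigoplus_{j\ge2}\big(J_3(24j)\oplus J_3(24j+30)\big).$$
The cohomology of $J_1(0),J_2(0),J_3(0)$ has $\nu$-series $(1+q^{24})/[78]$, $(1+q^{54})/[78]$ and $1$. So the two modules contribute
$$F_1=\frac{1+2q^{24}+q^{78}}{[78]}+\frac{q^{48}}{[24]},\qquad F_2=\frac{1+2q^{54}+q^{78}}{[78]}+\frac{q^{24}+q^{78}}{[24]}.$$

The Hochschild–Serre spectral sequence still converges after inverting $\beta$. Indeed, $\nu\ge-2$ on $H^*(\mathbb G_s,R)$ as in (3.1), and each normalized cobar factor of $\mathbb G_r$ adds at least 4 to $\nu$. Thus (4.1) gives the upper bound
$$\frac{(1+q^{-2})(1+q^6)(1+q^4)}{[18][72][162]}\left(\frac{[76]}{[2]}F_1+q^{22}F_2\right).$$
Clearing denominators verifies that
$$\frac{[76]}{[2]}F_1+q^{22}F_2=\frac{[124]+(q^{22}+q^{76})[26]}{[2][24]}.$$
This proves Proposition 4.1. ∎

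## 5. Classes that attain the bound

Let $x_4$ generate $H^4$. It is the reduction of an integral class which restricts on $T$, up to sign, to the quadratic form of the $E_8$ lattice. Using the Milnor operations, define odd derivations
$$D_1=Q_1,\qquad D_{i+1}=Q_{i+1}-x_4^{3^i}Q_i\quad(i\geq1),$$
and classes
$$e_i=D_ix_4,\qquad b_{ij}=D_je_i,\qquad b_i=b_{1,i+1},\qquad f_i=P^1e_{i+1}.$$
All these classes vanish on $BT$. So $e_i,f_i\in F^1H$ and, by parity, $b_{ij}\in F^2H$. We compute them on two subgroups.

### The subgroup $U_b$

Let $w\in W$ have order 3 and no fixed vector. Then $T^w\cong(\mathbb Z/3)^4$, and the centralizer of $w$ acts on it through $Sp_4(3)$. Choose a lift $\dot w\in N(T)$ of order 3 and put $U_b=T^w\times\langle\dot w\rangle$. All lifts of $w$ are $T$-conjugate, so $Sp_4(3)$ is realized by elements centralizing $\dot w$. (Compare [AGMV, Theorem 8.13].)

No root is trivial on $T^w$, since $1-w$ multiplies norms by 3. By transitivity of $Sp_4(3)$, each of the 80 nontrivial characters comes from exactly one $w$-orbit of roots. Hence
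$$\operatorname{ad}|_{U_b}=\operatorname{reg}-1+3(\chi+\bar\chi),\tag{5.1}$$
where $\chi$ is a nontrivial character of $U_b/T^w$.

Let $u=(u_1,\dots,u_4)$ and $v$ be degree one generators for the two factors. Put $z=Q_0u$ and $y=Q_0v$. Let $\omega=\frac12\langle u,u\rangle$, where $\langle\,,\rangle$ is the symplectic form.

**Lemma 5.1.** *After changing the signs of $x_4$ and $\omega$ if necessary, $x_4|_{U_b}=y^2+Q_0(\omega v)$.*

*Proof.* In degree 4, $\ker Q_0=S^2U_b^*\oplus Q_0\Lambda^3U_b^*$. Its $Sp_4(3)$-invariants are the classes $\lambda y^2+\mu Q_0(\omega v)$.

By (5.1), the centralizer $C$ of $\dot w$ has dimension 80. So $C=SU(9)/(\mathbb Z/3)$, and in a maximal torus of $C$ we have $\dot w=\exp(\ell/3)$ for a lattice vector with $(\ell,\ell)=8$. Hence $\lambda\ne0$.

Pull $x_4$ back to $\langle\dot w\rangle\times C$. The coefficient of $y$ is a class in $H^2(BC;k)$ which restricts on that torus to $\pm(\ell,-)\ne0$. Up to sign, it therefore classifies the cover $SU(9)\to C$. On $T^w$ it restricts to $\mu\omega$. If $\mu=0$, then $T^w$ lifts to $SU(9)$, and so $U_b$ lies in a torus. This is impossible, since (5.1) has no trivial summand. ∎

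Invert $y$, and put $u'=u-zv/y$ and $N=z^{(1)}-y^2z$. Here the superscript $(i)$ means the componentwise $3^i$-th power. Then
$$x_4=y^2+\varpi,\qquad\varpi=\tfrac12y\langle u',u'\rangle,\qquad x_4^3=y^6,\qquad D_iu'=N^{(i-1)}.$$
With $\xi_i=\langle N,N^{(i)}\rangle$, we obtain
$$e_i=y\langle N^{(i-1)},u'\rangle,\qquad b_{ij}=y\,\xi_{j-i}^{3^{i-1}}\quad(i<j),\qquad f_i=y^2e_{i+1}+\xi_iv.\tag{5.2}$$

Define Dickson invariants by
$$\prod_{n\in\operatorname{span}(N_1,\dots,N_4)}(X+n)=X^{81}-d_3X^{27}+d_2X^9-d_1X^3+d_0X.$$
By (5.1), the total Chern class of $\operatorname{ad}$ restricts to $X^{84}-d_3X^{30}+d_2X^{12}-\cdots$, with $X=1-y^2$. Since $X^3=1-x_4^3$, there are polynomials $c,c'$ in $x_4,c_{162},c_{216}$ that restrict to $d_3,d_2$. Moreover $c\equiv-c_{162}$ mod $x_4$.

The Moore determinant $\det(N,\dots,N^{(3)})$ is, up to sign, the Pfaffian $\xi_1^{10}-\xi_2^4+\xi_1^3\xi_3$, and $d_0$ is its square. Pairing the Dickson equation for $N$ with $N^{(1)}$ gives
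$$\xi_3^3=d_3\xi_2^3-d_2\xi_1^3+d_0\xi_1.$$
By Carlisle–Kropholler [Be, §8.3], the elements $\xi_1,\xi_2,\xi_3,d_3,d_2$ generate $k[N]^{Sp_4(3)}$. The relation and a dimension count then give:

- **(I1)** $y,\xi_1,\xi_2,\xi_3,d_3$ are algebraically independent.
- **(I2)** On each component of $\{\xi_1=0\}$, the functions $y,\xi_2,\xi_3,d_2$ are algebraically independent.

In $H[b_1^{-1}]$ define
$$\rho=b_{23}/b_1^3,\qquad\theta=\rho x_4-1,\qquad\kappa=\theta^2-2\rho\theta e_1e_2/b_1,\qquad\Pi=\rho^3b_1^{10}-b_2^4+b_1^3b_3,$$
$$\Omega_0=b_1e_3e_4-b_2e_2e_4+b_3e_2e_3,\qquad\Omega=\Omega_0+\rho(b_1^3e_1e_4-b_2^3e_1e_3)+\rho^4b_1^9e_1e_2.$$

**Lemma 5.2.** *On $U_b$ we have $\rho=y^{-2}=b_{24}/b_2^3$ and $\kappa=0$, and*
$$\begin{aligned}b_3^3&=cb_2^3-c'b_1^3+\rho^3b_1\Pi^2,\\ \theta\Pi&=\Omega,\\ b_2f_1-b_1f_2&=x_4(b_2e_2-b_1e_3)+e_1e_2e_3-\theta b_1^3e_1.\end{aligned}\tag{5.3}$$

*Proof.* The formula for $\rho$ and the first line follow from (5.2) and the Dickson relation. In particular $\theta=\rho\varpi$.

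There are only four variables $u'_i$, so $e_1\varpi^2=0$. Applying $D_2,D_3,D_4$ in turn gives
$$b_1\varpi^2=2e_1e_2\varpi,\qquad\varpi(b_1e_3-b_2e_2+b_{23}e_1)=e_1e_2e_3,\qquad\rho\varpi\Pi=\Omega.$$
The first identity says $\kappa=0$, and the third is the second line of (5.3). For the last line, combine the second identity with $b_2f_1-b_1f_2=(x_4-\varpi)(b_2e_2-b_1e_3)$. ∎

### The subgroup $U_a$

In $F_4\times G_2\subset E_8$, let $U_a$ be the product of the nontoral $(\mathbb Z/3)^3\subset F_4$ and the toral $(\mathbb Z/3)^2\subset G_2$. Both factors have Dynkin index 1, and the quadratic form of $G_2$ has rank 1 mod 3. By the formula for $F_4$ in [Br],
$$x_4|_{U_a}=\pm Q_0(u_1u_2u_3)\pm z_0^2,$$
where $u_1,u_2,u_3$ now belong to the first factor and $z_0$ is a nonzero linear form on the second.

Up to signs and a triangular change, the coefficient matrix of $e_1,e_2,f_1$ is the cofactor matrix of the rank 3 Moore matrix. So $e_1e_2f_1\ne0$.

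Up to sign, the classes $Q_2Q_1x_4$, $Q_3Q_1x_4$, $Q_3Q_2x_4$ are the Moore determinant and its products with the other two generators of the $SL_3(3)$-invariants. So $b_2/b_1$ is a polynomial, and $x_4,b_1,b_2,\rho$ are algebraically independent modulo nilpotents.

These four classes are pulled back from the quotient of $U_a$ by the centre of $SU(3)\subset G_2$. That centre has centralizer of type $E_6A_2$, so on it $\operatorname{ad}$ contains each nontrivial character 81 times, and $c\ne0$. Therefore:

- **(I3)** On $U_a$, the classes $x_4,b_1,b_2,\rho,c$ are algebraically independent modulo nilpotents.

### A basis

Give localizations of $H$ the induced filtration. Each class in the table has degree $n+2w$ and lies in $F^n$. We use the same letter for its image in $\operatorname{gr}^n$.

| class | $x_4,c,c'$ | $e_1,e_2,e_3,e_4$ | $f_1,f_2$ | $b_1,b_2,b_3$ | $\rho,\theta$ | $\kappa$ |
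|---|---|---|---|---|---|---|
| $n$ | $0$ | $1$ | $1$ | $2$ | $-4$ | $-8$ |
| $w$ | $2,162,216$ | $4,10,28,82$ | $12,30$ | $12,30,84$ | $0,2$ | $4$ |

Since $b_1\ne0$, (3.1) shows that $b_1$ is detected by $\pm\beta$. Let
$$\Xi=\{x_4^i:i\ge0\}\cup\{\rho^i:i\ge1\}.$$

**Proposition 5.3.** *The spectral sequence collapses after inverting $b_1$. Both $H[b_1^{-1}]$ and its associated graded $E[b_1^{-1}]$ are free over $k[b_1^{\pm1},b_2,c]\otimes\Lambda(e_1,e_2,f_1)$ on the following elements, where $i,j\geq0$:*
$$\text{(i)}\quad b_3^i\cdot\Xi\cdot\{1,e_3,e_4,\theta\},\qquad\qquad\text{(ii)}\quad\kappa\,x_4^i\rho^j.$$
*Restriction to $U_a$ and $U_b$ is jointly injective on $H[b_1^{-1}]$. Family (ii) spans the kernel of restriction to $U_b$.*

*Proof.* On $U_b$, the elements $e_1,\dots,e_4,f_1$ are a basis of the 1-forms over the fraction field of $k[y,z]$. Modulo $(e_1,e_2)$ we have $\theta=b_1e_3e_4/\Pi$. So the 32 products of $1,e_3,e_4,\theta$ with monomials in $e_1,e_2,f_1$ form a basis of the exterior algebra.

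Taking the lowest exterior degree in a linear relation replaces $x_4$ by $y^2$. By (I1), family (i) is therefore independent on $U_b$. Family (ii) vanishes on $U_b$. By (I3), $\kappa$ is a non-zero-divisor on $U_a$ and family (ii) is independent there.

After setting $b_1=1$, the generating function of all these monomials by $\nu$ is
$$\frac{(1+q^{-2})(1+q^4)(1+q^6)}{[2][18][24][162]}\left(\frac{[26](1+q^{22}+q^{76}+q^{26})}{[72]}+q^{52}\right)=(1+q^6)B_+.$$

In total degree $m$ we have $\nu=(m-13n)/2$. Thus $F$ induces an increasing filtration of $H/(b_1-1)$ by $\nu$, bounded below by (3.1). Its associated graded is $E_\infty/(b_1-1)$.

For every $\nu_0$, our independent monomials bound the dimension of the part with $\nu\le\nu_0$ from below. Proposition 4.1 bounds the corresponding dimension for $E_2$ from above by the same number. So all differentials vanish after localization, and the monomials form a basis compatible with the filtration. ∎

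The map $E[b_1^{-1}]\to k[\beta^{\pm1},\delta]$ induced by $R\to R/I$ is onto, and $\nu(\delta)=18$. It kills $x_4$ and the odd generators, while $\rho,b_3,c$ have $\nu>18$. Hence $b_2\mapsto\pm\delta$, and we may take $\mathfrak b=(b_1,b_2)$ in §3.

## 6. The second chart

The next lemma uses the familiar argument of Serre and Landweber on Steenrod-invariant ideals.

**Lemma 6.1.** *In $H$ and in $E$, every element killed by a power of $b_1$ is killed by a power of $b_2$.*

*Proof.* Both rings are Noetherian. Both carry reduced powers satisfying the Cartan formula; on $E$ these come from the simplicial space of §2. The relation $[P^9,Q_2]=Q_3$ and instability give
$$P^9b_1=Q_3Q_1x_4=b_2+x_4^9b_1.$$
Let $J$ be the ideal of $b_1$-power torsion. It is stable under $P^i$, which commutes with multiplication by $b_1^{3^j}$ when $3^j>i$. So $P_\lambda=\sum\lambda^iP^i$ is an automorphism of $J[[\lambda]]$.

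If $b_1^{3^j}$ kills $J$, then $P_\lambda(b_1)^{3^j}$ kills $J[[\lambda]]$. Its coefficient $(P^9b_1)^{3^j}$ therefore kills $J$, and so does $b_2^{3^j}$. ∎

Write $E_{\rm tors}=H^0_{\mathfrak b}(E)$. By Proposition 5.3 and Lemma 6.1, all boundaries in the spectral sequence lie in $E_{\rm tors}$. So the spectral sequence also collapses after inverting $b_2$.

Let $\mathcal M$ be the set of products of an element of $\Xi$ with a monomial of
$$k[b_2^{\pm1},b_3,c']\otimes\Lambda(e_1,e_2,e_3,e_4,f_2).$$

**Proposition 6.2.** *The element $b_1$ is a non-zero-divisor in $E[b_2^{-1}]$, and $\rho=b_{23}/b_1^3$ belongs to this ring. For every $j\geq1$,*
$$E[b_2^{-1}]/b_1^j=\frac{k[b_1,b_2^{\pm1},b_3,c',x_4,\rho]\otimes\Lambda(e_1,\dots,e_4,f_2)}{(b_1^j,\ \rho x_4\Pi-\Omega)},$$
*with basis $\bigcup_{0\leq i<j}b_1^i\mathcal M$. The relations (5.3) hold in this ring, with $\theta=\rho x_4$.*

*Proof.* Let $\mathcal R=\bigoplus_{n\in\mathbb Z}F^nH$ be the Rees ring, and let $\hbar$ denote $1\in F^{-1}H$. By Lemma 6.1, $b_1$ is a non-zero-divisor in $\mathcal R[b_2^{-1}]$ and in $\mathcal R[b_2^{-1}]/\hbar=E[b_2^{-1}]$. Put $\mathcal R_j=\mathcal R[b_2^{-1}]/b_1^j$.

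By the Venkov–Quillen finiteness theorem, the polynomial $(b_2/b_1)|_{U_a}$ is integral over $H^{\rm even}$. So there is a homogeneous element
$$\Phi=b_2^m+h_1b_2^{m-1}b_1+\dots+h_mb_1^m\in F^{2m}H$$
that vanishes on $U_a$. It is a unit in $\mathcal R_j$.

If $h$ vanishes on $U_b$, then $\Phi h$ is $b_1$-power torsion by Proposition 5.3, and hence $b_2$-power torsion. So $h=0$ in $\mathcal R_j$. Consequently (5.3) and $b_{23}=\rho b_1^3$ hold in $\mathcal R_j$, where we interpret $\rho$ as $b_{24}/b_2^3$ and $\theta$ as $\rho x_4-\hbar^4$. In particular $b_1^3$ divides $b_{23}$ in $\mathcal R[b_2^{-1}]$, and the two meanings of $\rho$ agree in every $\mathcal R_j$.

Let $\mathcal S_j\subset\mathcal R_j$ be the subring generated by $\hbar$, $b_1$ and $\mathcal M$. By the relations it contains $b_{23}$, $c$ and $f_1$. It also contains $\Pi^{-1}$, since $\Pi\equiv-b_2^4$ mod $b_1$. We have $\rho x_4=\hbar^4+\Omega/\Pi$, and $\Omega$ lies in the nilpotent ideal $(e_1,\dots,e_4)$. So the elements of $\hbar^lb_1^i\mathcal M$, for $l\ge0$ and $0\le i<j$, span $\mathcal S_j$.

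These elements are independent, even after restriction to $U_b$. Indeed, on a component of $\{\xi_1=0\}$ the Moore determinant is $\pm\xi_2^4\neq0$. So (5.2) and (I2) show that $\mathcal M$ is independent modulo $b_1$.

Finally, let $h\in\mathcal R[b_2^{-1}]$. By Proposition 5.3, there is a $j$ such that $b_1^jh$ maps into $\mathcal S_{j+1}$. Its image in $\mathcal S_j$ is zero, so its expansion involves only terms with $i=j$. Cancelling $b_1^j$ shows that $h$ maps into $\mathcal S_1$. Thus $\mathcal S_1=\mathcal R_1$, and hence $\mathcal S_j=\mathcal R_j$ for all $j$.

Setting $\hbar=0$ gives the basis. The displayed presentation follows, because its right side is spanned by the same monomials. ∎

## 7. A plane cubic

On $\operatorname{Proj}k[b_1,b_2]$, let $\mathcal H^n$ be the quasi-coherent sheaf with sections $E[b_i^{-1}]^n$ on the two charts. Lemma 3.2 gives, for $n\ge1$,
$$0\to E^n_{\rm tors}\to E^n\to H^0(\mathcal H^n)\to0,\qquad E^n_{\rm tors}\cong H^1(\mathcal H^{n-1}).\tag{7.1}$$
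Put $Z=k[x_4,c,c']$.

**Proposition 7.1.** *For $n\ge0$, the $Z$-module $H^1(\mathcal H^n)$ is free, with Hilbert series $\tau_{n+1}$. In particular it vanishes for $n\ge3$.*

*Proof.* By Proposition 6.2, $\rho$ is a global section of $\mathcal H^{-4}$. We first compute $\overline{\mathcal H}=\mathcal H/\rho\mathcal H$.

**Step 1: a presentation.** Let $\mathcal Q$ be the sheaf of the graded-commutative $Z$-algebra with generators $b_1,b_2,b_3,e_1,\dots,e_4,f_1,f_2$ and relations
$$b_3^3=cb_2^3-c'b_1^3,\qquad\Omega_0=0,\qquad b_2f_1-b_1f_2=x_4(b_2e_2-b_1e_3)+e_1e_2e_3.\tag{7.2}$$
We claim that $\mathcal Q\cong\overline{\mathcal H}$.

On the first chart, the differences of the two sides of (5.3) are combinations of family (ii). The leading terms of that family are divisible by $\rho$. So (7.2) holds there, and the resulting map from $\mathcal Q$ is onto by Proposition 5.3.

Let $Q_2$ and $\overline H_2$ be the rings of sections of $\mathcal Q$ and $\overline{\mathcal H}$ on the second chart. By Proposition 6.2, (7.2) holds in $\overline H_2/b_1^j$ for all $j$. It also holds after inverting $b_1$. By Krull's intersection theorem it holds in $\overline H_2$.

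Proposition 6.2 shows that $Q_2\to\overline H_2$ is an isomorphism modulo every $b_1^j$. The ring $Q_2$ is free over $k[x_4,c',b_1,b_2^{\pm1},b_3]$. So the map is injective and, by Krull's theorem again, $\overline H_2$ has no $b_1$-torsion. For $h\in\overline H_2$, some $b_1^jh$ lies in $Q_2\cap b_1^j\overline H_2=b_1^jQ_2$. Hence $h\in Q_2$.

Finally, $\mathcal Q$ has no $b_2$-torsion on the first chart, so the map is injective there too. This proves the claim.

**Step 2: the cubic.** Let $\mathcal O$ be the structure sheaf of the plane cubic $b_3^3=cb_2^3-c'b_1^3$ over $Z$. This curve is finite over $\mathbb P^1_Z$. The module $H^1(\mathcal O(j))$ has the $Z$-basis
$$b_3^l\,b_1^{-i}b_2^{-i'},\qquad 0\le l\le2,\quad i,i'\ge1,\quad l-i-i'=j.$$
It is zero for $j>0$. For $j=0,-1,-2$, the weights of the basis are
$$\{126\},\qquad\{42,96,114\},\qquad\{-42,12,30,66,84,102\}.$$

Let $\mathcal T$ be the cokernel of
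$$\Omega_0:\mathcal O(-1)\to\mathcal O\{e_2e_3,e_2e_4,e_3e_4\}.$$
The map $H^1(\mathcal O(j-1))\to H^1(\mathcal O(j))^3$ is dual to multiplication by linear forms. It is an isomorphism for $j=0$ and split injective for $j=-1$. Therefore:

- $H^1(\mathcal T(j))=0$ for $j\ge0$;
- $H^0(\mathcal T)$ is spanned by $e_2e_3,e_2e_4,e_3e_4$, and $H^0(\mathcal T(-1))=0$;
- $H^1(\mathcal T(-1))$ is free of rank 3.

The three products have weights $38,92,110$, and $\Omega_0$ has weight 122. Subtracting the two lists of weights shows that the generators of $H^1(\mathcal T(-1))$ have weights $134,152,206$.

Let $\mathcal E=\big(\mathcal O\text{-algebra }\Lambda(e_1,\dots,e_4)\big)/(\Omega_0)$, graded by $n$ and including all twists, so that $\mathcal E^{n+2}=\mathcal E^n(1)$. Since $e_2e_3e_4=0$ in $\mathcal E$,
$$\mathcal E^0=\mathcal O\oplus e_1\{e_2,e_3,e_4\}\mathcal O(-1)\oplus\mathcal T(-1),\qquad\mathcal E^1=\{e_1,\dots,e_4\}\mathcal O\oplus e_1\mathcal T(-1).$$
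Reading off weights, for $n\ge0$ the module $H^1(\mathcal E^n)$ is free over $Z$, and its generators are counted by $\eta_n$.

**Step 3: the extension.** On the chart $b_i\ne0$, the sheaf $\mathcal Q$ is free over $\mathcal E$ on $1$ and $f_i/b_i$. The latter element has $n=-1$ and weight 0. By (7.2), there is an exact sequence
$$0\to\mathcal E^n\to\overline{\mathcal H}^n\to\mathcal E^{n+1}\to0.$$
Its connecting map is multiplication by the Čech class
$$\left[\frac{f_1}{b_1}-\frac{f_2}{b_2}\right]=\left[\frac{e_1e_2e_3}{b_1b_2}\right].$$
This class is killed by each $e_i$ and by $b_1,b_2$. It is killed by $b_3$ because $\Omega_0=0$.

For $0\le n\le2$, Step 2 shows that $H^0(\mathcal E^{n+1})$ is spanned over $Z$ by nonconstant monomials in the $b_i$ and $e_i$. For $n\ge3$, the target $H^1(\mathcal E^n)$ is zero. So the connecting map vanishes for all $n\ge0$, and $H^1(\overline{\mathcal H}^n)$ is free with series $\tau_{n+1}$.

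**Step 4: return to $\mathcal H$.** The functor $H^1$ is right exact on a projective line, so
$$H^1(\mathcal H^{n+4})\xrightarrow{\ \rho\ }H^1(\mathcal H^n)\to H^1(\overline{\mathcal H}^n)\to0$$
is exact. By Lemma 3.1 and Serre vanishing, $H^1(\mathcal H^n)=0$ for large $n$. Descending induction gives vanishing for $n\ge3$. The same sequence then gives $H^1(\mathcal H^n)\cong H^1(\overline{\mathcal H}^n)$ for all $n\ge0$. ∎

## 8. Proofs of the theorems

**Proof of Theorem A.** By (7.1) and Proposition 7.1, $E^n_{\rm tors}=0$ for $n\ge4$. Every boundary lies in $E_{\rm tors}$ and has $n\ge5$. So the mod 3 spectral sequence collapses.

For the integral statement, let $\partial:E^n\to E^{n+1}$ be the algebraic Bockstein. Form the sheaves $\mathcal H^n$ using $(\beta,\delta)$ in place of $(b_1,b_2)$; their cohomology is unchanged. The complex $(\mathcal H^\bullet,\partial)$ is exact, because $\partial([s^3]/\beta)=\pm1$ and $\partial([r^3]/\delta)=\pm1$ on the two charts.

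Its sheaf of cycles in degree $n$ is a quotient of $\mathcal H^{n-1}$, and so has no $H^1$ for $n\ge4$. Since $E^n=H^0(\mathcal H^n)$ for $n\ge4$, the complex $(E,\partial)$ is exact in degrees $n\ge5$.

The integral $E_2^{n,w}$ is finite for $n>0$. For $n\ge5$ it is therefore killed by 3 and injects into $E^{n,w}$. Comparison with the mod 3 spectral sequence shows that all integral differentials vanish.

Surjectivity of the edge maps follows. Together with [KM2], this proves the Kameko–Mimura conjecture. ∎

**Proof of Theorem B.** There is an exact sequence
$$0\to H^0(\mathcal H^n)\to E[b_1^{-1}]^n\to\big(E[b_1^{-1},b_2^{-1}]/E[b_2^{-1}]\big)^n\to H^1(\mathcal H^n)\to0.$$
Counting the basis of Proposition 5.3 by $\nu$ and by parity, the second term has Hilbert series
$$\tfrac12\sum_\pm(\pm q^6)^n(1\pm q^6)B_\pm.$$

By Proposition 6.2, the quotient in the third term has basis $\bigcup_{i\ge1}b_1^{-i}\mathcal M$. In the grading $w-15n$, the even generators $b_2,b_1^{-1},x_4,\rho,b_3,c'$ have degrees $0,18,2,60,54,216$. The odd generators $e_1,\dots,e_4,f_2$ have degrees $-11,-5,13,67,15$. Since $q^{18}/[18]=-1/[-18]$, the third term has series
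$$-\tfrac12\sum_\pm(\pm q^{15})^n(1\pm q^{15})A_\pm.$$

Now (7.1) and Proposition 7.1 show that $E^n$ has series $\sigma_n+\sigma_{n+1}$ for $n\ge1$.

The normalized integral cobar complex is finite and free in each weight, and its rational cohomology is $S_{\mathbb Q}^W$. So its Euler characteristic is $M$, and $E^0$ has series $M+\sigma_1$. Multiplying the series of $E^n$ by $u^n$ and summing gives the stated formula. ∎

**Proof of Theorem C.** The group $E_8$ has exactly two conjugacy classes of maximal nontoral elementary abelian 3-subgroups, both of rank 5 [AGMV, Theorem 8.13]. The subgroups $U_a$ and $U_b$ represent them, since $b_1$ is nonzero on both and $\kappa$ vanishes on only one.

On each of these subgroups, $b_1$ is a non-zero-divisor. The kernel of restriction to the toral elementary abelian subgroups is $F^1H$. So Proposition 5.3 shows that $K$ is the $b_1$-power torsion in $F^1H$. In particular $\operatorname{gr}^nK\subset E^n_{\rm tors}$ for $n\ge1$.

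Conversely, let $h\in F^nH^m$ represent an element of $E^n_{\rm tors}$, with $n\ge1$. Then $h$ lies in $F^{n'}$ of both $H[b_1^{-1}]$ and $H[b_2^{-1}]$, for some $n'>n$. Its images in $\operatorname{gr}^{n'}$ define a global section of $\mathcal H^{n'}$. By (7.1) and Theorem A, this section is represented by some $h'\in F^{n'}H^m$.

Replacing $h$ by $h-h'$ increases $n'$ and does not change the class of $h$ in $E^n$. By (3.1), $F^{n'}H[b_1^{-1}]$ vanishes in degree $m$ for large $n'$. After finitely many steps, therefore, $h\in K$.

Thus
$$\operatorname{gr}K=E^1_{\rm tors}\oplus E^2_{\rm tors}\oplus E^3_{\rm tors}.$$
By Proposition 7.1, these summands are free over $k[x_4,c,c']$, of ranks $20,10,3$, with series $\tau_1,\tau_2,\tau_3$. Hence $K$ is free of rank 33. Its lowest class has $n=1$ and $w=56$, and so has degree 113. ∎
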